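\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\iu}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Iso}{Iso}
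\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Universality of Steklov-Isospectral Sets]
{Every Compact Metric Space Is a Steklov-Isospectral Set of Convex Plane Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonempty compact metrizable space is homeomorphic to the set of all congruence classes of smooth bounded plane domains with some fixed Steklov spectrum. The spectrum can be chosen so that all these domains are strictly convex, real-analytic, and as close to a disk as desired. In particular, for every $n\geq1$ some spectrum is shared by exactly $n$ domains. This strengthens the construction of isospectral pairs by Hu, Shi, and Tang. For convex domains, it shows that compactness is the only topological restriction on an isospectral set.
\end{abstract}

\subjclass[2020]{Primary 58J53; Secondary 35P05, 30C35}
\keywords{Steklov spectrum, isospectral sets, universality, conformal welding, Grunsky coefficients}

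\maketitle

\section{Introduction}

Kac asked whether a plane domain can be recovered from its Dirichlet eigenvalues \cite{Kac}, and Gordon, Webb, and Wolpert showed that in general it cannot \cite{GWW}. Once uniqueness fails, the inverse problem becomes that of describing \emph{all} domains with a given spectrum. We study it for the Steklov spectrum. Below, a \emph{domain} is a bounded connected open subset of $\C$ with smooth boundary. Its Steklov eigenvalues
\[
0=\sigma_0<\sigma_1\leq\sigma_2\leq\cdots
\]
are the numbers $\sigma$, repeated according to multiplicity, for which some nonzero harmonic function satisfies $\partial_\nu u=\sigma u$ on the boundary. They form the spectrum of the Dirichlet-to-Neumann operator $\Lambda$. We refer to the surveys \cite{CGGS,GP} for background.

Several results limit the supply of domains with a given Steklov spectrum. The number of boundary components and their lengths are spectral invariants \cite{GPPS}, and the disk is the only domain with its spectrum \cite{Edward,GPPS}. Jollivet and Sharafutdinov proved $C^\infty$-compactness for isospectral families of simply connected, possibly multisheet, domains \cite{JS}. Jin and Wang recently extended compactness to plane domains of any connectivity \cite{JW}.

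Nonuniqueness was established only recently. Hu, Shi, and Tang \cite{HST} combined Sunada's method with degree-seven polynomial covers to produce pairs of noncongruent, strictly convex, real-analytic isospectral domains near the disk. This settled \cite[Open Problem~6]{GP}. Ammari and Colbrook then obtained a similar pair for the Neumann--Poincar\'e operator \cite{AC}. These constructions exhibit two members of an isospectral set, but they do not determine the set. In particular, they leave open the question of Malkovich and Sharafutdinov \cite[Section~1]{MS} of how many solutions the inverse Steklov problem can have.

\subsection{Isospectral sets and main result}

Let $\Iso(\Omega)$ be the set of congruence classes of domains having the same Steklov spectrum as $\Omega$. Congruences may reverse orientation. We give this set the $C^\infty$ topology: classes converge if they have representatives whose boundaries converge in $C^\infty$.

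\begin{problem}
Which topological spaces occur as $\Iso(\Omega)$?
\end{problem}

To our knowledge, no set $\Iso(\Omega)$ with more than one point has been determined before. We show that every compact metrizable space occurs.

\begin{theorem}\label{thm:main}
Let $\cK$ be a nonempty compact metrizable space. There are $\eps_0>0$ and domains $\Omega_{t,\eps}$, indexed by $t\in\cK$ and $0<\eps<\eps_0$, with the following properties.
\begin{enumerate}
\item Each $\Omega_{t,\eps}$ is strictly convex, has real-analytic boundary of length $2\pi$, and has no nontrivial symmetry. No two of these domains are congruent.
\item The Steklov spectrum of $\Omega_{t,\eps}$, with multiplicities, does not depend on $t$.
\item Every domain with this spectrum is congruent to one of the $\Omega_{t,\eps}$. The map $t\mapsto[\Omega_{t,\eps}]$ is a homeomorphism from $\cK$ onto the whole isospectral set.
\item As $\eps\to0$, the domains $\Omega_{t,\eps}$ converge to the unit disk in $C^\infty$, uniformly in $t$.
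\end{enumerate}
\end{theorem}

The competing domains in (iii) are not assumed to be convex, simply connected, analytic, or close to the disk. When $\cK$ has two points, we recover the main theorem of \cite{HST}, with the added conclusion that there is no third domain. Other choices give isospectral sets of any finite cardinality, countably infinite sets, Cantor sets, arcs, closed manifolds, and the Hilbert cube. Among convex domains the theorem gives a complete answer.

\begin{corollary}
A nonempty topological space is homeomorphic to the set of all congruence classes of convex domains with some fixed Steklov spectrum if and only if it is compact and metrizable.
\end{corollary}

\begin{proof}
Sufficiency follows from Theorem~\ref{thm:main}. Conversely, such a set is metrizable, since curvature as a function of arc length embeds it in the quotient of a Fr\'echet space by $O(2)$. By \cite[Theorem~1.3]{JS}, every sequence in it has a subsequence whose suitably normalized Riemann maps converge in $C^\infty$ to an immersion of the closed disk. The limit of the boundaries is a convex curve, and the eigenvalues pass to the limit.
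\end{proof}

\subsection{Proof strategy}

Some of our tools are classical. We describe a domain by the coefficients $b_m$ of a conformal welding and express $\Lambda$ through the Grunsky matrix, as is done for Fredholm eigenvalues in \cite{Schiffer,AC}. Each pair $\sigma_{2k-1},\sigma_{2k}$ is then governed by a $2\times2$ matrix, by a reduction familiar from Hill's equation \cite{Poschel}. As for that equation \cite{MT}, free parameters come from open gaps. The idea of designing a system of equations with a prescribed solution space comes from the universality theorems for configurations and linkages \cite{KM,Mnev}.

The first step turns the spectrum into such a system. When $b_m$ decays fast, the spectrum prescribes, up to small errors, the numbers $|b_m|$ and the moduli of the diagonal Grunsky coefficients. A trace inequality forces the same decay on every isospectral domain. We close all gaps except a sparse sequence. For suitable moduli, the remaining equations become a small perturbation of the recursion
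\[
y_k^2=y_{k-1}-c_k.
\]
Here the $y_k$ are rescaled differences of arguments of the $b_m$, and the numbers $c_k$ are spectral data at our disposal. At each gap of the sparse sequence one variable is free, and we embed $\cK$ in the cube of free variables. Negative square roots are ruled out by the next equation.

The second step removes every solution that does not come from $\cK$. For $c_k=3/16$ the recursion has an attracting fixed point $3/4$ and a repelling fixed point $1/4$. Orbits below the latter terminate, so the recursion can decide an inequality to arbitrary precision. The perturbation couples late equations to early variables. Given an unwanted solution, we use this coupling to design a late block of numbers $c_k$ whose inequality fails near that solution and holds over $\cK$. Countably many such blocks define the spectrum.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} introduces the coordinates and the spectral invariants. Section~\ref{sec:proof} derives the recursion, constructs the blocks, and proves Theorem~\ref{thm:main}.

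\section{Analytic preliminaries}\label{sec:prelim}

\subsection{Welding coordinates and a trace inequality}

Let $\T$ be the unit circle. Let $\Omega$ be simply connected with perimeter $2\pi$, and let $\Gamma:\T\to\partial\Omega$ be a positively oriented arc-length parametrization. By the welding theorem for smooth circle diffeomorphisms \cite{Kirillov}, there is a unique smooth embedding of $\{|z|\geq1\}$ of the form
\[
g(z)=z+\sum_{m\geq2}b_mz^{1-m}
\]
such that $\Gamma\circ g^{-1}$ extends to a conformal map $F$ from the interior of $g(\T)$ onto $\Omega$.

The condition $|F'\circ g|=1/|g'|$ on $\T$ determines $F$ up to a rigid motion, so $b=(b_m)$ determines the domain. Conversely, for every $g$ that is $C^\infty$-close to the identity, this condition defines a map $F$ close to the identity, and hence a strictly convex domain $\Omega_b$ close to the disk. It depends continuously on $g$ in $C^\infty$. Its boundary is real-analytic if $g$ continues holomorphically across $\T$. Two domains are congruent exactly when their coefficients are related by
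\begin{equation}\label{eq:gauge}
b_m\mapsto e^{\iu ma}b_m\quad\text{or}\quad b_m\mapsto e^{\iu ma}\bar b_m,\qquad a\in\R.
\end{equation}

The Grunsky coefficients of $g$ are defined by
\begin{equation}\label{eq:grunsky}
\sum_{i,j\geq1}\gamma_{ij}z^{-i}\zeta^{-j}
=-\log\frac{g(z)-g(\zeta)}{z-\zeta}=\sum_{l\geq1}\frac{X^l}{l},
\qquad X=\sum_{i,j\geq1}b_{i+j}z^{-i}\zeta^{-j}.
\end{equation}
Note that $\gamma_{k1}=b_{k+1}$. The symmetric matrix $Z=(\sqrt{ij}\,\gamma_{ij})$ has rapidly decreasing entries. Its norm on $\ell^2$ is less than one, because $g(\T)$ is a quasicircle \cite[Section~9.4]{Pommerenke}. Put
\[
\cZ=\begin{pmatrix}0&\bar Z\\ Z&0\end{pmatrix},
\]
and let $N$ multiply the $n$th coordinate of each block by $n$.

\begin{proposition}\label{prop:trace}
In the basis $(z^n)_{n\geq1},(z^{-n})_{n\geq1}$ of functions of mean zero on $\T$,
\begin{equation}\label{eq:DN}
\Lambda=N^{1/2}(1-\cZ)(1+\cZ)^{-1}N^{1/2}.
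\end{equation}
Moreover, for every $k\geq1$,
\begin{equation}\label{eq:apriori}
4k^2|b_{k+1}|^2\leq\sum_{n\geq k}(\sigma_{2n-1}+\sigma_{2n}-2n).
\end{equation}
\end{proposition}

\begin{proof}
The $n$th Faber polynomial of $g$, composed with $g$, equals $z^n+n\sum_j\gamma_{nj}z^{-j}$. This function is therefore the trace of a holomorphic function on $\Omega$. With $z=e^{\iu x}$, the operator $\Lambda$ acts as $-\iu\partial_x$ on such traces and as $\iu\partial_x$ on their conjugates. In the basis $z^{\pm n}/\sqrt n$ this says $\Lambda(1+\cZ)=N(1-\cZ)$, which is \eqref{eq:DN}.

Thus $V=\Lambda-N$ is of trace class. The diagonal blocks of $(1-\cZ)(1+\cZ)^{-1}$ are those of $(1+\cZ^2)(1-\cZ^2)^{-1}\geq1+2\cZ^2$. Hence both diagonal entries of $V$ with index $n$ are at least $2n|Z_{n1}|^2=2n^2|b_{n+1}|^2$.

Let $\Pi_k$ and $\Pi_k^0$ project onto the first $2k$ eigenvectors of $\Lambda$ and of $N$. Ky Fan's minimum principle, applied to each operator, gives
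\[
\tr(\Pi_kV)\leq\sum_{n\leq k}(\sigma_{2n-1}+\sigma_{2n}-2n)\leq\tr(\Pi^0_kV).
\]
So the full series has sum $\tr V$, and its tail over $n\geq k$ is at least $\tr((1-\Pi^0_{k-1})V)$. This proves \eqref{eq:apriori}.
\end{proof}

\subsection{Weights and a class of error terms}

We will need to know how strongly each error term depends on each coefficient. Fix $0<\rho<1$ and an integer $i_0$. Put $n_i=2^{2^i}$ and $\langle m\rangle=1+|m|$. Define $f:\Z\to(0,\infty)$ by $f(m)=\rho^{2|m|}$ for $m\leq0$ and, for $m\geq0$, by
\[
\frac{f(m+1)}{f(m)}=
\begin{cases}\rho^{-1/2}&\text{if $|m-6n_i|\leq i$ for some $i\geq i_0$},\\1&\text{otherwise.}\end{cases}
\]
We call the intervals $|m-6n_i|\leq i$ \emph{ramps}. Take $i_0$ so large that $f(m)\leq\langle m\rangle$ for all $m$. Set
\[
w_m=\langle m\rangle^{-5}f(m),\qquad
p(M,m)=\min(m,\langle M-m\rangle)\frac{w_mw_{M-m}}{w_M}\quad(M,m\geq2).
\]
In the rest of this section, constants may depend on $\rho$.

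\begin{lemma}\label{lem:p}
With $D=\min(\langle m\rangle,\langle M-m\rangle)$, we have
\[
C^{-D}\leq p(M,m)\leq32D^{-3},\qquad \sum_{j\geq2}p(M,j)p(j,m)\leq Cp(M,m).
\]
\end{lemma}

\begin{proof}
The lower bound holds because the ratios $w_{m+1}/w_m$ are bounded above and below. For $a,b\in\Z$ put $d=\min(\langle a\rangle,\langle b\rangle)$. Then $f(a)f(b)\leq d\,f(a+b)$. For $a,b\geq0$ this follows from monotonicity, and otherwise from $f(m+1)\leq\rho^{-2}f(m)$. Hence $w_aw_b\leq32d^{-4}w_{a+b}$, which gives the upper bound. Finally, for $a=M-j$ and $b=j-m$,
\[
\min(j,\langle a\rangle)\min(m,\langle b\rangle)\leq d^2\min(m,\langle a+b\rangle).
\]
So the $j$th term of the sum is at most $32d^{-2}p(M,m)$.
\end{proof}

Consider complex variables $x_j$, each ranging over a disk or a horizontal strip. Each has a \emph{level} $m_j\geq2$, and the number of variables of any one level is bounded. For a function $G$ that is holomorphic in each variable, let $\|G\|_M$ be $\sup|G|$ plus the least $L$ for which
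\[
|G(x)-G(x')|\leq L\sum_jp(M,m_j)|x_j-x_j'|.
\]
This is a Banach algebra norm. Functions of finite norm are continuous on bounded sets in the product topology. For a family of functions, each with an assigned level $M$, we write $G=\cO(\eta)$ if $\|G\|_M\leq C\eta$ throughout the family.

\begin{lemma}\label{lem:rules}
The following rules hold.
\begin{enumerate}
\item $\|G\|_M\leq C\|G\|_m/p(M,m)$.
\item The class $\cO(\eta)$ is preserved when each $x_j$ is replaced by a function with values in the range of $x_j$ and with uniformly bounded Lipschitz constant at level $m_j$.
\item Let $G_j(x,x')=\cO(\eta)$ at level $m_j$ for $\sup|x_j|<1$, where $x'$ denotes further variables. If $\eta$ is small, the system $x_j=G_j(x,x')$ has a unique solution, and it satisfies $x_j(x')=\cO(\eta)$.
\item If $\|G\|_M<\infty$ and $|\partial_jG|\leq\pi_j$ on the strips $|\operatorname{Im}x_j|<1$, then at real points
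\[
|D^2G[v,v']|^2\leq\sum_j\pi_j|v_j|^2\cdot\sum_j\pi_j|v'_j|^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from Lemma~\ref{lem:p}. In (iii), the map is a contraction in $\ell^\infty$, and by (ii) its iterates starting at $0$ are uniformly $\cO(\eta)$. In (iv), Cauchy's estimate for $\partial_jG$, in directions with entries of modulus one, gives $\sum_i|\partial_i\partial_jG|\leq\pi_j$. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{A complete system of spectral invariants}

For a small $r>0$, write
\[
b_m=r^ma_m=r^mw_m\beta_m,\qquad\|\beta\|=\sup_m|\beta_m|<\beta_0,
\]
where $\beta_0$ is a small constant. In estimates we treat $\beta_m$ and $\bar\beta_m$ as independent variables of level $m$. Bars and squared moduli are then understood through their holomorphic extensions.

Give the coefficient of $z^{-i}\zeta^{-j}$ in a series the level $M=i+j$, and normalize it by $r^Mw_M$. In a product of two series with $i,j\geq1$, a coefficient of level $M$ contains at most $\min(m,M-m)$ products of coefficients of levels $m$ and $M-m$. By Lemma~\ref{lem:p}, if the normalized coefficients of the factors are $\cO(\eta)$ and $\cO(\eta')$, those of the product are $\cO(\eta\eta')$. Thus \eqref{eq:grunsky} gives $\|\gamma_{ij}\|_{i+j}\leq Cr^{i+j}w_{i+j}$, and
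\begin{equation}\label{eq:P}
r^{-2k}\gamma_{kk}=a_{2k}+P_k,\qquad
P_k=\sum_{m=2}^{k-1}(m-1)a_ma_{2k-m}+\frac{k-1}2a_k^2+\cdots\quad(k\geq2).
\end{equation}
The omitted monomials have degree at least three, and their indices add up to $2k$. In particular $|P_k|\leq Cw_{2k}\|\beta\|^2$, and we take $C\beta_0\leq1/2$. Put $\hat\gamma_k=(a_{2k}+P_k)/w_{2k}$.

\begin{proposition}\label{prop:invariants}
For small $r$ there are functions of $\beta$,
\[
A_m=|\beta_m|^2+\cO(r),\qquad G_k=|\hat\gamma_k|^2+\cO(r),\qquad B_k=\hat\gamma_k+\cO(r)\qquad(m,k\geq2),
\]
of levels $m$, $2k$, and $2k$, with the following properties.
\begin{enumerate}
\item Two domains $\Omega_b$ with $\|\beta\|<\beta_0$ are isospectral if and only if they have the same values of all $A_m$ and $G_k$.
\item For such a domain, $G_k=0$ if and only if $B_k=0$.
\item Every domain isospectral to $\Omega_b$ is simply connected with perimeter $2\pi$, and its coefficients satisfy $\|\beta'\|\leq C(\|\beta\|+\sqrt r)$.
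\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:DN}, the eigenvalue equation is equivalent to $(N-\sigma)v=(N+\sigma)\cZ v$. Fix $k\geq1$ and put $\sigma=k(1-\tau)/(1+\tau)$ with $|\tau|\leq1/(5k)$, so that $|\sigma-k|\leq1/2$. Let $\Pi$ project onto the two coordinates with index $k$. The diagonal operator $R=(N+\sigma)(N-\sigma)^{-1}(1-\Pi)$ has entries $|R_n|\leq5n$. Eliminating $(1-\Pi)v$ leaves the equation $\tau\Pi v=E(\tau)\Pi v$, with the $2\times2$ matrix
\[
E(\tau)=\Pi\cZ(1-R\cZ)^{-1}\Pi.
\]

Lemmas~\ref{lem:p} and~\ref{lem:rules}(i) give
\[
\|Z_{kj}\|_{k+1}\leq C\sqrt k\,r^{k+1}w_{k+1}(Cr)^{j-1},\qquad \|Z_{ij}\|_{k+1}\leq(Cr)^{i+j}.
\]
Summing the Neumann series, we obtain
\begin{equation}\label{eq:E}
E(\tau)=k\begin{pmatrix}0&\bar\gamma_{kk}\\\gamma_{kk}&0\end{pmatrix}+kR_1|b_{k+1}|^2I+E',
\qquad\|E'\|_{k+1}\leq Ckr^{2k+3}w_{k+1}^2.
\end{equation}
Since $p(2k,k+1)=kw_{k+1}w_{k-1}/w_{2k}$, the last two terms have norm at most $Cr^{2k+2}w_{2k}$ at level $2k$. At either level, \eqref{eq:E} and Cauchy's estimate give
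\[
\|E(\tau)\|\leq(Cr)^{2k},\qquad\|E(\tau)-E(0)\|\leq(Cr)^{2k+2}|\tau|.
\]
By Rouch\'e's theorem, $\det(\tau-E(\tau))$ has exactly two zeros $\mu_k\pm\nu_k$, both inside the circle $|\tau|=r^{3k/2}$. For an actual domain we have $\|\Lambda-N\|=O(r^2)$, so these zeros correspond to $\sigma_{2k-1}$ and $\sigma_{2k}$. (A double eigenvalue makes $\tau-E(\tau)$ vanish and so gives a double zero.)

On that circle, the quotient $\det(\tau-E(\tau))/\det(\tau-E(0))$ differs from $1$ by at most $(Cr)^{2k+2}$ in either norm. Integrating its logarithm against $d\tau$ and $\tau\,d\tau$ compares the power sums of the zeros of the two determinants. Writing $E_{ij}$ for the entries of $E(0)$, we get
\begin{gather*}
\|\mu_k-\tfrac12(E_{11}+E_{22})\|\leq(Cr)^{7k/2+2},\\
\|\nu_k^2-E_{12}E_{21}-\tfrac14(E_{11}-E_{22})^2\|\leq(Cr)^{5k+2}.
\end{gather*}
By \eqref{eq:E}, the asserted expansions therefore hold for $A_2=\nu_1^2/(r^2w_2)^2$ and
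\[
A_{k+1}=\frac{1-k}{1+k}\,\frac{\mu_k}{kr^{2k+2}w_{k+1}^2},\qquad
G_k=\frac{\nu_k^2}{(kr^{2k}w_{2k})^2},\qquad
B_k=\frac{E(\mu_k)_{21}}{kr^{2k}w_{2k}}\qquad(k\geq2).
\]

The numbers $A_m$ and $G_k$ are spectral invariants, and they determine $|\nu_1|$ and all $\sigma_j$ with $j\geq3$. The zeta-regularized determinant of $\Lambda$ on a simply connected domain depends only on the perimeter \cite{EW}. Hence $\sigma_1\sigma_2$ is also determined. For fixed $\nu_1$ this product is strictly decreasing in $\mu_1$, and (i) follows.

For an actual domain and real $\tau$, the matrix $E(\tau)$ is Hermitian with equal diagonal entries. If $\nu_k=0$, then $E(\mu_k)=\mu_kI$, so $B_k=0$. If $B_k=0$, then $E(\mu_k)$ is scalar. Both numbers $\mu_k\pm\nu_k$ then lie within $O(r|\nu_k|)$ of that scalar, so $\nu_k=0$. This proves (ii).

The first assertion of (iii) is contained in \cite{GPPS}. For $\Omega_b$, the estimates above give
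\[
|\sigma_{2n-1}+\sigma_{2n}-2n|\leq Cn(|\mu_n|+\nu_n^2)\leq Cn^2r^{2n+2}w_{n+1}^2(\|\beta\|^2+r).
\]
Sum over $n\geq k$ and apply \eqref{eq:apriori} to the other domain.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We choose parameters in the following order. First $\lambda>0$ is a small absolute constant, and $\rho=\lambda^8$. Next $i_0$ is large, and then $\delta>0$ is small. Finally $\eps>0$ is any sufficiently small number, and $r=\eps^{20}$. The sets of \emph{free} and \emph{dependent} indices are
\[
\cF=\{n_i:i\geq i_0\},\qquad\cD=\{6,7,\dots\}\setminus\cF.
\]

\subsection{Reduction to a sequence of angles}

In this subsection, constants may depend on $\lambda$ and $\delta$. Define
\begin{gather*}
\alpha_2=\alpha_3=\eps^3,\qquad\alpha_4=\eps^4,\qquad\alpha_5=\eps^2,\qquad\alpha_7=\lambda\eps^3,\\
\alpha_m=\delta\eps^3w_m\quad(m\geq9\text{ odd}),\qquad\alpha_{2k}=6\lambda\alpha_{2k-5}\quad(k\in\cF).
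\end{gather*}
We first impose the spectral conditions
\begin{equation}\label{eq:S1}
w_m^2A_m=\alpha_m^2\quad\text{whenever $\alpha_m$ is defined},\qquad G_k=0\quad(k\geq3,\ k\notin\cF).
\end{equation}
With $\kappa=\cos(\pi/12)$, we also impose
\begin{equation}\label{eq:S2}
\begin{gathered}
w_4G_2^{1/2}=\alpha_4+\tfrac12\kappa\alpha_2^2,\qquad
w_6A_6^{1/2}=\alpha_3^2+\kappa\alpha_2\alpha_4,\\
w_8A_8^{1/2}=2\alpha_3\alpha_5+\tfrac32\kappa\alpha_4^2,\qquad
w_{10}A_{10}^{1/2}=2\alpha_5^2+\sqrt2\,\alpha_3\alpha_7,\\
G_k=A_{2k}\quad(k\in\cF).
\end{gathered}
\end{equation}
The only invariants not yet fixed are the $A_{2k}$ with $k\in\cD$. We replace them by the numbers $\Phi_k$ defined by
\[
w_{2k}A_{2k}^{1/2}=4\alpha_5\alpha_{2k-5}+2\alpha_3\alpha_{2k-3}\Phi_k.
\]

For $5\leq n\leq(k+3)/2$, put
\[
h_{kn}=(n-2)\frac{\alpha_{2n-3}\,\alpha_{2k+3-2n}}{\alpha_3\,\alpha_{2k-3}},
\]
with an extra factor $1/2$ if $2n=k+3$. Let $\lambda_6=0$, let $\lambda_k=2h_{k5}$ if $k-1\in\cF$, and let $\lambda_k=h_{k5}$ otherwise. Our unknowns will be angles $\theta=(\theta_n)_{n\geq6}$ in $\R/2\pi\Z$, where $\theta_n$ has level $2n-3$. We put $\theta_5=\pi/4$ and $u_k=\theta_k-\theta_{k-1}$.

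\begin{proposition}\label{prop:angles}
There is a family of domains $\Omega(\theta)$, continuous from the product topology to the $C^\infty$ topology, with $\|\beta\|\leq C\eps^2$ and the following properties.
\begin{enumerate}
\item These domains satisfy \eqref{eq:S1} and \eqref{eq:S2}, are pairwise noncongruent, and have no nontrivial symmetry.
\item Suppose that $\Omega_b$ satisfies $\|\beta\|<\beta_0$, \eqref{eq:S1}, and \eqref{eq:S2}, and that $\Phi_k\geq1+0.98\lambda_k$ whenever $k-1\in\cF$. Then $\Omega_b$ is congruent to some $\Omega(\theta)$.
\item For $k\in\cD$, at level $2k$ and on strips of any fixed width,
\begin{equation}\label{eq:Phi}
\begin{split}
\Phi_k(\theta)={}&\cos u_k+\lambda_k\cos(\tfrac\pi4-u_{k-1})\\
&+\sum_{6\leq n\leq(k+3)/2}h_{kn}\cos(\theta_n+\theta_{k+3-n}-\theta_{k-1})+\Xi_k+\cO(\eps).
\end{split}
\end{equation}
Here $\Xi_k=0$ unless $k\in\cF+\cF$. Both $\Xi_k$ and the sum are $\cO(\delta)$, with a constant independent of $\delta$.
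\item Replacing every $\theta_n$ by $\theta_n+(n-3)a$, with $a\in\R$, changes $\Phi_k$ by at most $C|a|$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first solve \eqref{eq:S1}. If $\alpha_m$ is defined, write $a_m=\alpha_me^{\varrho_m+\iu\vartheta_m}$. The other indices are the $2k$ with $k\geq3$ and $k\notin\cF$; for them write $\beta_{2k}=\eps^3x_{2k}$. By Proposition~\ref{prop:invariants}, the conditions \eqref{eq:S1} read
\[
\varrho_m=\cO(\eps^{12}),\qquad a_{2k}=-P_k+w_{2k}\cO(r).
\]
The second equation has the form $x_{2k}=\cO(\eps)$. Since $|P_k|\leq Cw_{2k}\|\beta\|^2$ and $C\beta_0\leq1/2$, every solution with $\|\beta\|<\beta_0$ has $\|\beta\|\leq C\eps^2$, and hence has small $\varrho_m$ and $x_{2k}$. Lemma~\ref{lem:rules}(iii) gives exactly one solution for each choice of the arguments $\vartheta_m$.

For this solution, all $\beta_m$ with $m\neq5$ are $\cO(\eps^3)$, and those just eliminated are $\cO(\eps^4)$. In \eqref{eq:P}, a quadratic monomial has two indices of equal parity, and a cubic monomial has an even index. So, up to $w_{2k}\cO(\eps^7)$, only quadratic monomials with no eliminated factor remain in $P_k$. For small $k$, using $a_6=\cO(\eps^6)$, we have more precisely
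\begin{gather*}
P_2=\tfrac12a_2^2,\qquad P_3=a_3^2+a_2a_4+\cO(\eps^9),\\
P_4=2a_3a_5+\tfrac32a_4^2+\cO(\eps^9),\qquad P_5=2a_5^2+2a_3a_7+\cO(\eps^7).
\end{gather*}
For $k\geq6$, the term $4a_5a_{2k-5}$ has size $\eps^5w_{2k}$, and the rest of $P_k$ is $w_{2k}\cO(\eps^6)$.

Next we solve \eqref{eq:S2}. Introduce $\theta_n=\arg(a_{2n-3}/a_3)$ for $n=4$ and $n\geq6$, and
\begin{gather*}
\phi_2=\arg\frac{a_4}{a_2^2},\qquad\phi_3=\arg\frac{a_2a_4}{a_3^2},\qquad\phi_4=\arg\frac{a_3a_5}{a_4^2},\qquad\phi_5=\arg\frac{a_3a_7}{a_5^2},\\
\phi_k=\arg\frac{a_{2k}}{a_5a_{2k-5}}\quad(k\in\cF).
\end{gather*}
The angle $\phi_k$ has level $2k$. We have
\[
\vartheta_2=\theta_4-\phi_2-\phi_3-\phi_4,\qquad\vartheta_4=2\vartheta_2+\phi_2,\qquad2\vartheta_3=\vartheta_2+\vartheta_4-\phi_3.
\]
So the new angles determine all $\vartheta_m$ up to the half-turn $a_m\mapsto(-1)^ma_m$. We fix a branch of $\vartheta_3$. The expansion
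\begin{equation}\label{eq:modulus}
|A+B|=|A|+|B|\cos\arg(B/A)+O(|B|^2/|A|)
\end{equation}
comes from a convergent power series, so it is valid in our Banach algebras. It turns \eqref{eq:S2} into
\[
\cos\phi_k=\cos\phi_k^0+\cO(\eps),\qquad
\phi_2^0=\phi_3^0=\phi_4^0=\tfrac\pi{12},\quad\phi_5^0=\tfrac\pi4,\quad\phi_k^0=\tfrac\pi2\ \ (k\in\cF).
\]
By Lemma~\ref{lem:rules}(iii), for every choice of signs there is exactly one solution $\phi_k=\pm\phi_k^0+\cO(\eps)$ as a function of the $\theta_n$. Rotations in \eqref{eq:gauge} preserve the $\phi_k$, and reflections change their signs. Each congruence class thus has exactly one representative with $\theta_4=0$, with the plus sign in $\phi_5$, and with the chosen branch. Let $\Omega(\theta)$ be the representative with all signs positive. No nontrivial map \eqref{eq:gauge} fixes its coefficients, since $a_2a_3\neq0$ and $\phi_5\neq-\phi_5$. This proves (i).

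For $k\in\cD$ and any representative, we compute $\Phi_k$ by applying \eqref{eq:modulus} to $P_k$ with $A=4a_5a_{2k-5}$. The products of odd coefficients give $\cos u_k$, the term $h_{k5}\cos(\frac\pi4-u_{k-1})$ when $k\geq7$, and the sum in \eqref{eq:Phi}. The products $a_{2i}a_{2j}$ with $i,j\in\cF$ give $\Xi_k$. The bounds $\cO(\delta)$ follow from Lemma~\ref{lem:p}. The only other product is $a_2a_{2k-2}$, present when $k-1\in\cF$. It contributes
\[
h_{k5}\cos(\phi_{k-1}-\phi_2-\phi_3-\phi_4-u_{k-1}).
\]
If these four signs are positive, then $\phi_{k-1}-\phi_2-\phi_3-\phi_4=\frac\pi4+\cO(\eps)$, and we get (iii). Otherwise this angle is at distance at least $\frac\pi6-O(\eps)$ from $\frac\pi4$ modulo $2\pi$. Then $\Phi_k\leq1+\kappa\lambda_k+O(\delta)+O(\eps)$. Since $\kappa<0.97$ and $\lambda_k\geq\lambda$ for these $k$, this proves (ii).

Finally, before the normalization $\theta_4=0$, the functions $\Phi_k$ are $\cO(1)$, and hence uniformly Lipschitz in $\theta_4$. They are invariant under rotations, which act by $\theta_n\mapsto\theta_n+(n-3)a$. This gives (iv).
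\end{proof}

\subsection{A quadratic recursion}

From now on, $C$, $c>0$, and the constants in $O(\cdot)$ are absolute unless a dependence is shown.

Put $s_k=\lambda$ for $k\in\cF\cup\{7\}$. Define the other scales $s_k$, $k\geq6$, by
\[
s_k^2=\sqrt2\,\lambda_ks_{k-1}\quad(k-1,k\in\cD),\qquad s_k^2=\lambda^2\lambda_k\quad(k-1\in\cF),
\]
where the case $k=7$ defines $s_6$. For $k\geq8$ we have $3\lambda\rho^2\leq\lambda_k\leq C\lambda$. Hence all $s_k$ are at most $C\lambda$, and for $k\geq7$ they are bounded below in terms of $\lambda$. Also $s_k\geq\lambda$ if $k+1\in\cF$, since such indices lie far beyond the last ramp. Write
\[
u_k=s_ky_k\quad(k\in\cD),\qquad u_k=\tfrac\pi4+s_ky_k\quad(k\in\cF),\qquad|s_ky_k|\leq\pi.
\]
Put $q_k(y)=2s_k^{-2}(1-\cos s_ky)$. For $k\in\cD$, put
\[
\ell_k(y)=\begin{cases}
s_{k-1}^{-1}(\sin s_{k-1}y+\cos s_{k-1}y-1)&\text{if }k-1\in\cD,\\
\frac34-q_{k-1}(y)&\text{if }k-1\in\cF,\\
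\frac34&\text{if }k=6.
\end{cases}
\]
Up to $O(\lambda)$ in $C^2[-3,3]$, we have $q_k(y)=y^2$, and $\ell_k(y)=y$ in the first case. Let $\cE_k$ be $2s_k^{-2}$ times the second line of \eqref{eq:Phi}. By the choice of $\delta$ and then $\eps$, the number $\sup_k\|\cE_k\|_{2k}$ is smaller than any prescribed function of $\lambda$.

The function $2s_k^{-2}\Phi_k$ differs from $\ell_k(y_{k-1})-q_k(y_k)+\cE_k$ by a constant. Prescribing the remaining invariants therefore amounts to choosing the constants $c_k$ in the system
\begin{equation}\label{eq:rec}
q_k(y_k)=\ell_k(y_{k-1})-c_k+\cE_k(y),\qquad k\in\cD.
\end{equation}
We always take $c_k\in[0.15,1]$. For $k-1\in\cF$, the prescribed value of $\Phi_k$ is $1+\lambda_k+\frac12\lambda^2\lambda_k(c_k-\frac34)$, so the inequality in Proposition~\ref{prop:angles}(ii) holds.

Let $Y=[-3,3]^{\{6,7,\dots\}}$, with a metric inducing the product topology. Put
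\[
\Sigma=\{y\in Y:y_k\geq0.1\text{ whenever }k,k+1\in\cD\}.
\]

\begin{lemma}\label{lem:confine}
Every solution of \eqref{eq:rec} belongs to $\Sigma$.
\end{lemma}

\begin{proof}
On the full range of the variables, $q_k(y)\geq0.4y^2$, and $\ell_k(y)\leq\max(y,0)$ if $k-1\in\cD$. Since $c_k-\cE_k\geq0.1$, equation \eqref{eq:rec} gives $\ell_k(y_{k-1})\geq0.1$. So $y_{k-1}\geq0.1$ if $k-1\in\cD$, and $|y_{k-1}|\leq2$ if $k-1\in\cF$. Finally, $0.4y_k^2\leq\max(y_{k-1},\frac34)$ gives $|y_k|\leq3$ by induction.
\end{proof}

To construct solutions we use a truncation. Let $Q_k:\R\to[0.1,3]$ be the inverse of $q_k|_{[0.1,3]}$, extended by constants. The \emph{truncated system} is
\begin{equation}\label{eq:trunc}
y_k=Q_k\bigl(\ell_k(y_{k-1})-c_k+\cE_k(y)\bigr),\qquad k\in\cD.
\end{equation}
For $y\in Y$ the upper truncation is never active. So the $k$th equations of \eqref{eq:trunc} and \eqref{eq:rec} agree whenever $y_k>0.1$. Put $J=[0.65,0.85]$. Comparison with the map $y\mapsto\sqrt{y-c_k}$ gives two properties of solutions of \eqref{eq:trunc} in $Y$.
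\begin{enumerate}[label=\textup{(J\arabic*)}]
\item Let $k\in\cD$ and $c_k\leq0.22$. Then $y_k\in J$ if $k=6$, if $k-1\in\cD$ and $y_{k-1}\in J$, or if $k-1\in\cF$ and $y_{k-1}\in[0,0.1]$.
\item Consider consecutive dependent indices with $c_k=\frac3{16}+O(\lambda)$. Once $y_k\geq0.3$, the sequence stays above $0.3$ and enters $J$ within an absolute number of steps.
\end{enumerate}

The following weights will measure the influence of $\theta_n$ on a distant ramp:
\[
s=3\sqrt2\,\lambda\rho^2,\qquad\omega_n=2\delta s^{-2}(n-2)w_{2n-3}\rho^{n-3},\qquad\varpi_n=\sup_{j\geq n}\rho^{(n-j)/2}\omega_j\qquad(n\geq6).
\]
We have $\omega_{n+1}\geq\rho\omega_n/3$, and $\omega_j/\omega_n\leq\rho^{j-n}f(2j-3)/f(2n-3)$ for $j\geq n$. The ramps are short and far from $2\cF$. Consequently,
\begin{equation}\label{eq:varpi}
\tfrac13\rho\varpi_n\leq\varpi_{n+1}\leq\lambda^4\varpi_n,\qquad\varpi_n=\omega_n\quad\text{if $n\in\cF$ or $n+1\in\cF$}.
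\end{equation}
We may assume that $\sum\omega_n\leq\lambda^8$. Write $\|d\|_1=\sum\varpi_n|d_n|$ and $\|d\|_2^2=\sum\varpi_nd_n^2$. In these norms the dependent variables are small compared with the free ones.

\begin{lemma}\label{lem:dependent}
Let $y,y^*\in Y$, and put $d=y-y^*$ and $\Delta_n=\theta_n-\theta_n^*=\sum_{j\leq n}s_jd_j$. Then
\begin{equation}\label{eq:Delta}
\|\Delta\|_2\leq C\|d\|_2,\qquad\sum_n\varpi_n\Delta_{n-1}^2\leq C\lambda^4\|d\|_2^2.
\end{equation}
Suppose that $y_n,y_n^*\geq0.1$ and $\Phi_n(y)=\Phi_n(y^*)$ for all $n$ in a set $\cD'\subset\cD$. Then
\[
\|\one_{\cD'}d\|_2^2\leq C\lambda^4\|d\|_2^2,\qquad\|\one_{\cD'}d-Td\|_1\leq C\lambda^4\|d\|_2^2.
\]
Here $T$ is a linear operator, depending only on $y^*$ and $\cD'$, whose norm for $\|\cdot\|_1$ is $O(\lambda^4)$.
\end{lemma}

\begin{proof}
We have $\Delta_n^2\leq C\sum_{j\leq n}2^{n-j}d_j^2$. So \eqref{eq:varpi} gives \eqref{eq:Delta}, and likewise $\|\Delta\|_1\leq C\|d\|_1$.

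Put $\pi_{nj}=\|\cE_n\|_{2n}\,p(2n,2j-3)$. The kernel $p(2n,2j-3)$ has bounded row sums and is at most $C(\lambda)\rho^{3(j-n)}$ for $j>n$. By \eqref{eq:varpi} and the smallness of $\cE_n$, we may assume
\[
\sum_j\pi_{nj}\leq\lambda^4,\qquad\sum_n\varpi_n\pi_{nj}\leq\lambda^4\varpi_j.
\]
For $n\in\cD'$, both $y$ and $y^*$ satisfy $y_n=q_n^{-1}(\ell_n(y_{n-1})+\cE_n(y)-\mathrm{const})$, with the same constant and the inverse taken on $[0.1,3]$. Let $(Td)_n$ be the differential of the right side at $y^*$, and put $(Td)_n=0$ for $n\notin\cD'$. By Taylor's formula and Lemma~\ref{lem:rules}(iv), for $n\in\cD'$,
\begin{align*}
|d_n|+|(Td)_n|&\leq C|d_{n-1}|+C\sum_j\pi_{nj}|\Delta_j|,\\
d_n^2+|d_n-(Td)_n|&\leq Cd_{n-1}^2+C\sum_j\pi_{nj}\Delta_j^2.
\end{align*}
The bound on $Td$ holds for arbitrary $d$. Multiply by $\varpi_n$ and sum.
\end{proof}

\subsection{A threshold on distant ramps}

Let $K=3n_i$ and $i\to\infty$. For fixed $k\in\Z$, the index $K+k$ eventually lies outside $\cF$, $\cF+1$, and $\cF+\cF$, and $2(K+k)$ lies deep inside a ramp. Hence $\lambda_{K+k}\to3\lambda\rho^2$ and $s_{K+k}\to s$. The functions $q_{K+k}$, $\ell_{K+k}$, and $Q_{K+k}$ converge to the corresponding functions $q$, $\ell$, and $Q$ with scale $s$.

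\begin{lemma}\label{lem:limit}
Along a subsequence of $K$, there are continuous functions $\cE^\infty_k(\theta,x)$, for $k\in\Z$ and $x\in[-3,3]^\Z$, with the following properties.
\begin{enumerate}
\item If $y^{(K)}\to y$ in $Y$ and $y^{(K)}_{K+j}\to x_j$ for all $j$, possibly along a further subsequence, then $\cE_{K+k}(y^{(K)})\to\cE_k^\infty(\theta(y),x)$.
\item $|\cE_k^\infty|\leq\lambda$ and $|\cE_k^\infty(\theta,x)-\cE_k^\infty(\theta,x')|\leq\lambda\sup_j100^{-|j-k|}|x_j-x_j'|$.
\item We have
\[
\cE_k^\infty(\theta,x)=\sum_{n\geq6}\omega_n\cos\Bigl(\theta_n-s\sum_{j=k+4-n}^{k-1}x_j\Bigr)+\cR_k(\theta,x),
\]
where $|\partial_{\theta_n}\cR_k|\leq\lambda^4\omega_n$ and $|D_\theta^2\cR_k[\Delta,\Delta]|\leq\lambda^4\|\Delta\|_2^2$.
\item $|D_x^2\cE_k^\infty[e,e]|\leq C\|e\|_\infty^2$ and $|D_\theta D_x\cE_k^\infty[\Delta,e]|\leq C\|\Delta\|_2\|e\|_\infty$.
\end{enumerate}
\end{lemma}

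\begin{proof}
Regard $\cE_{K+k}$ as a function of the angles $\theta_n$ with $n<K/2$ and $\xi_j=\theta_{K+j}$ with $j\geq-K/2$. Let these range over closed strips modulo $2\pi$. By the upper bound in Lemma~\ref{lem:p}, for each $k$ we get an equicontinuous family on a compact product. A diagonal subsequence converges uniformly, for every $k$, to a function of $(\theta,\xi)$.

Apply Proposition~\ref{prop:angles}(iv) with $a=a_0/K$. It shows that the limit is unchanged when $a_0$ is added to all $\xi_j$. So it depends only on $\theta$ and the differences $\xi_j-\xi_{j-1}$. Substituting $sx_j$ for these differences defines $\cE_k^\infty$ and gives (i).

For fixed $m\in\Z$ and $M=2(K+k)$, we have $w_{M-m}/w_M\to\rho^{m/2}$. Therefore
\begin{gather*}
2s_{K+k}^{-2}h_{K+k,n}\to\omega_n,\qquad\lim p(M,2n-3)\leq C(\lambda)\delta^{-1}\omega_n,\\
\lim p\bigl(M,2(K+j)-3\bigr)\leq C(\lambda)\rho^{|j-k|}.
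\end{gather*}
The sum in \eqref{eq:Phi} thus produces the sum in (iii), and $\cR_k$ comes from the term $\cO(\eps)$. For small $\delta$ and then small $\eps$, on strips of half-width one,
\[
|\partial_{\theta_n}\cR_k|\leq\lambda^4\omega_n,\qquad|\partial_{\theta_n}\cE^\infty_k|\leq C\omega_n,\qquad|\partial_{\xi_j}\cE_k^\infty|\leq\lambda^2\rho^{|j-k|}.
\]
Normalize $\xi_k=0$. A change $e$ in $x$ then moves $\xi_j$ by at most the sum of $|e_i|$ over $i$ between $j$ and $k$. Parts (ii)--(iv) follow from these bounds and Lemma~\ref{lem:rules}(iv).
\end{proof}

From now on $K$ belongs to this subsequence. Put
\[
\cG_k(\theta,x)=\ell(x_{k-1})-q(x_k)+\cE_k^\infty(\theta,x).
\]
Fix angles $\theta^*$ and a \emph{reference sequence} $v\in\R^\Z$, by which we mean one with
\[
|v_k-\tfrac34|\leq0.01\quad(k<0),\qquad v_k=\tfrac14\quad(k\geq0).
\]
Let $c_k^*=\cG_k(\theta^*,v)$. Then $c_k^*\in[0.15,0.22]$ for $k<0$, $c_0^*\in[0.6,0.8]$, and $c_k^*=\frac3{16}+O(\lambda)$ for $k>0$.

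For arbitrary $\theta=\theta^*+\Delta$, consider the equations $\cG_k(\theta,x)=c_k^*$ with $k\neq0$. Solve the $k$th equation for $x_k$ if $k<0$ and for $x_{k-1}$ if $k>0$, by inverting $q$ and $\ell$ respectively. The result is a contraction with constant $0.7$ on a small $\ell^\infty$-ball about $v$. Its fixed point $\tilde x=\tilde x(\theta)$ satisfies
\begin{equation}\label{eq:xtilde}
\|\tilde x-v\|_\infty\leq C\min\Bigl(\lambda,\sum_n\omega_n|\Delta_n|\Bigr)\leq C\lambda^4\|\Delta\|_2.
\end{equation}
The \emph{threshold function} is the defect in the omitted equation:
\[
H(\theta)=\cG_0(\theta,\tilde x(\theta))-c_0^*.
\]
Note that $H(\theta^*)=0$.

\begin{lemma}\label{lem:threshold}
Let $0<\eta\leq0.1$ and $c_k^\sharp=c_k^*+\eta\one_{k=0}$.
\begin{enumerate}
\item If $H(\theta)<\eta$, no $x\in[0.1,3]^\Z$ satisfies $\cG_k(\theta,x)=c_k^\sharp$ for all $k$.
\item Let $H(\theta)>\eta$. Suppose that $x_k\in J$ for $k<0$ and that
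\begin{equation}\label{eq:limtrunc}
x_k=Q\bigl(\ell(x_{k-1})-c_k^\sharp+\cE_k^\infty(\theta,x)\bigr)\qquad(k\in\Z).
\end{equation}
Then there is $k_1\geq0$ such that $x_{k_1}>0.3$ and $x_k>0.2$ for $0\leq k\leq k_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A sequence as in (i) would also satisfy \eqref{eq:limtrunc}. So let $x$ be any solution of \eqref{eq:limtrunc}. Put
\[
e=x-\tilde x,\qquad h=H(\theta)-\eta,\qquad e_k^*=\sup_j100^{-|j-k|}|e_j|.
\]
Subtracting the equations for $x$ and $\tilde x$ gives
\[
e_k=m_k\bigl((1+O(\lambda))e_{k-1}+h\one_{k=0}+O(\lambda e_k^*)\bigr),
\]
where $m_k$ is a difference quotient of $Q$. If the truncation is inactive, then $m_k=(1+O(\lambda))/(x_k+\tilde x_k)$. If it is active, then $|e_k|\geq0.14$, while the two arguments of $Q$ differ by at most $2$. In all cases $1/20\leq m_k\leq4$.

The relation can therefore be solved in either direction, which gives
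\[
|e_j|\leq30(|e_{j\pm1}|+|h|)+O(\lambda e_j^*).
\]
For $j\neq k$, use the neighbor of $j$ closer to $k$ and multiply by $100^{-|j-k|}$. We obtain
\[
e_k^*\leq\max\bigl(|e_k|,\,(0.3+O(\lambda))e_k^*+30|h|\bigr).
\]
Hence $e_k^*\leq|e_k|+C|h|$. Since $e_k^*\leq100e_{k-1}^*$, we arrive at the scalar recursion
\begin{equation}\label{eq:scalar}
e_k=m_k\bigl((1+O(\lambda))e_{k-1}+h\one_{k=0}+O(\lambda h)\bigr).
\end{equation}

In case (i), $h<0$ and the truncation is never active. If $k<0$ and $e_k>0$, then $m_k\leq0.7$. So \eqref{eq:scalar} gives $\sup_{k<0}e_k\leq C\lambda|h|$, and then $e_0<0$. If $k\geq0$ and $e_k<0$, then $m_k\geq1.9$. By induction, $e_k\leq(3/2)^kh$ for $k\geq0$. This contradicts the boundedness of $e$.

In case (ii), $h>0$ and $m_k\leq3/4$ for $k<0$. So $|e_k|\leq C\lambda h$ for $k<0$, and $e_0>0$. If $k\geq0$ and $\tilde x_k<x_k\leq0.3$, then $m_k\geq1.7$. Thus $e_k\geq(3/2)^kh$ until $x_k$ first exceeds $0.3$, and this must eventually happen.
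\end{proof}

\subsection{Separating an unwanted sequence}

Every compact metrizable space embeds in the Hilbert cube, so we may assume $\cK\subset[0,0.1]^\cF$. Call a sequence $y\in\Sigma$
\begin{itemize}
\item \emph{wanted} if $y|_\cF\in\cK$ and $y_k\geq1/2$ whenever $k+1\in\cF$;
\item \emph{unwanted} if $y|_\cF\notin\cK$, or if $y_k<0.1$ for some $k$ with $k+1\in\cF$.
\end{itemize}
For $y^*\in\Sigma$, let $W(y^*)$ be the compact set of wanted $y$ such that $\Phi_k(y)=\Phi_k(y^*)$ for all $k\in\cD$.

\begin{proposition}\label{prop:separate}
Let $y^*$ be unwanted, with angles $\theta^*$. There are a reference sequence $v$ and $\eta\in(0,0.1]$ such that $H(\theta(y))>\eta$ for all $y\in W(y^*)$.
\end{proposition}

\begin{proof}
We expand $H$ to second order at $\theta^*$, and choose $v$ to cancel the linear terms in the first free variables.

Fix an index $n_*$ with $n_*+1\in\cF$ as follows. If $y^*_{n_*}<0.1$ for some such index, take the first one. Otherwise $n_*$ will be taken large at the end. Put
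\[
\cI=\{n\in\cF:n<n_*\},\qquad\cD'=\{n\in\cD:n<n_*\}.
\]
For $y\in W(y^*)$, Lemma~\ref{lem:dependent} applies with this $\cD'$. We use its notation.

\emph{Expansion of the threshold.}
For any reference sequence there is $\psi\in\ell^1(\Z)$ with $\psi_0=1$ and $\sum_k\psi_kD_x\cG_k(\theta^*,v)=0$. Indeed, this system reads $\psi_{j+1}=2v_j\psi_j$ up to an operator of norm $O(\lambda)$ on $\ell^1$. Solving for $\psi_j$ when $j<0$ and for $\psi_{j+1}$ when $j\geq0$ gives a contraction. So $\psi$ depends continuously on $v$, and it is within $O(\lambda)$ in $\ell^1$ of a positive sequence bounded by $0.7^{|k|}$. In particular, $\Psi=\sum_k\psi_k$ lies in $[1,C]$.

We have $H(\theta)=\sum_k\psi_k\bigl(\cG_k(\theta,\tilde x)-\cG_k(\theta^*,v)\bigr)$, since only the term $k=0$ is nonzero. Expand this sum at $(\theta^*,v)$. The terms linear in $\tilde x-v$ cancel. By Lemma~\ref{lem:limit}, \eqref{eq:xtilde}, and \eqref{eq:Delta},
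\begin{equation}\label{eq:H}
H(\theta)=\mathcal L(d)+\sum_n\omega_n\operatorname{Re}\bigl[z_n(e^{\iu\Delta_n}-1-\iu\Delta_n)\bigr]+O(\lambda^4\|d\|_2^2),
\end{equation}
where
\[
z_n=\sum_k\psi_k\exp\iu\Bigl(\theta_n^*-s\sum_{j=k+4-n}^{k-1}v_j\Bigr)
=\Psi\exp\iu\Bigl(\theta_n^*-s\sum_{j=4-n}^{-1}v_j\Bigr)+O(\lambda).
\]
The linear form $\mathcal L(d)=\sum_j\mathcal L_jd_j$ does not depend on $y$. Its coefficients are
\[
\mathcal L_j=s_j\sum_{n\geq j}\omega_n\bigl(-\operatorname{Im}z_n+O(\lambda^4)\bigr)=O(\varpi_j).
\]
Put $\mathcal L'=\mathcal L(1-T)^{-1}$. By Lemma~\ref{lem:dependent},
\begin{equation}\label{eq:Lprime}
\mathcal L'_j=\mathcal L_j+O(\lambda^4\varpi_j),\qquad
\mathcal L(d)=\sum_{j\notin\cD'}\mathcal L_j'd_j+O(\lambda^4\|d\|_2^2).
\end{equation}

\emph{Choice of the reference sequence.}
Let $\chi\in[-1,1]^\cI$ and $\chi_{n_*}=\pi/2$. We choose $v$, depending affinely on $\chi$, so that
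\[
\theta_n^*-s\sum_{j=4-n}^{-1}v_j\equiv\pi+\chi_n\pmod{2\pi}\qquad(n\in\cI\cup\{n_*\}).
\]
This is possible because, for large $i_0$, each of these sums contains at least $1000/s$ terms that do not occur in the previous ones. These terms can shift the left side by any amount in $[-10,10]$.

For $n\in\cI\cup\{n_*\}$ we now have $z_n=-\Psi e^{\iu\chi_n}+O(\lambda)$. Also $\varpi_n=\omega_n$ and $s_n\geq\lambda$. So \eqref{eq:varpi} and \eqref{eq:Lprime} give
\[
\mathcal L'_n=s_n\omega_n\bigl(\Psi\sin\chi_n+O(\lambda)\bigr).
\]
These numbers depend continuously on $\chi$. By the Poincar\'e--Miranda theorem, we can choose $\chi$ so that $\mathcal L_n'=0$ for all $n\in\cI$. Then $\chi_n=O(\lambda)$ for $n\in\cI$, and $c\lambda\omega_{n_*}\leq\mathcal L'_{n_*}\leq C\omega_{n_*}$.

\emph{Positivity.}
For every $n$, the real part in \eqref{eq:H} vanishes to second order at $\Delta_n=0$ and has bounded second derivative. If $n\in\cI$, that derivative is at least $1/2$ for $|\Delta_n|\leq6\lambda$. Since $\Delta_n=s_nd_n+\Delta_{n-1}$, the real part is at least
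\[
c\lambda^2d_n^2-C\Delta_{n-1}^2\quad(n\in\cI),\qquad-C\lambda^2d_n^2-C\Delta_{n-1}^2\quad(n\notin\cI).
\]
Put $S=\sum_{n\in\cI}\omega_nd_n^2$. We have $|d_n|\leq6$ and $\sum_{n>n_*}\varpi_n\leq C\lambda^4\omega_{n_*}$. So Lemma~\ref{lem:dependent} gives $\|d\|_2^2\leq C(S+\omega_{n_*})$. Inserting these bounds, \eqref{eq:Lprime}, and Lemma~\ref{lem:dependent} into \eqref{eq:H}, we find
\[
H(\theta)\geq c\lambda^2S+\mathcal L'_{n_*}d_{n_*}-C\lambda^2\omega_{n_*}.
\]

If $y^*_{n_*}<0.1$, then $d_{n_*}\geq0.4$, and so $H(\theta)\geq c\lambda\omega_{n_*}$. Otherwise $y^*|_\cF\notin\cK$. By compactness of $\cK$, the sum $S$ then has a positive lower bound that is independent of $y$ and of all large $n_*$. Since $\omega_{n_*}\to0$, a large $n_*$ again gives a positive lower bound for $H$ on $W(y^*)$. Take $\eta$ smaller than this bound.
\end{proof}

\subsection{Construction of the spectrum}

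We first transfer the separation from the limit system to a finite block of equations.

\begin{lemma}\label{lem:block}
Let $y^*$ be unwanted. There are an open neighborhood $U\subset Y$ of $y^*$, an integer $L$, and numbers $c_k^\sharp\in[0.15,1]$ with the following properties. Let $K$ be large, and let $(c_k)$ be any choice of constants with $c_{K+k}=c_k^\sharp$ for $|k|\leq L$.
\begin{enumerate}
\item No solution of \eqref{eq:rec} lies in $U$.
\item Let $y\in Y$ solve \eqref{eq:trunc}, with $y|_\cF\in\cK$ and $y_{K-L-1}\in J$. Suppose that the $y_k$ with $k\leq L$ obey the lower bounds required of wanted sequences. Suppose also that some $y'\in U$ has $\Phi_k(y')=\Phi_k(y)$ for all $k\in\cD$ with $k\leq L$. Then $y_{K+k}>0.1$ for $|k|\leq L$, and $y_{K+L}\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $v$ and $\eta$ from Proposition~\ref{prop:separate}, and $c^\sharp$ from Lemma~\ref{lem:threshold}. Let $U$ be the ball of radius $1/L$ about $y^*$. We claim that every large $L$ works. Otherwise there is a sequence of counterexamples $y^{(K)}$, all to (i) or all to (ii), with $L\to\infty$ and $K/L\to\infty$. Pass to a subsequence along which $y^{(K)}\to y$ and $y^{(K)}_{K+j}\to x_j$ for all $j$.

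For counterexamples to (i), we have $y=y^*$. By Lemmas~\ref{lem:confine} and~\ref{lem:limit}, $x\in[0.1,3]^\Z$ and $\cG_k(\theta^*,x)=c_k^\sharp$ for all $k$. This contradicts Lemma~\ref{lem:threshold}(i), because $H(\theta^*)=0$.

For counterexamples to (ii), we have $y\in W(y^*)$, so $H(\theta(y))>\eta$. By (J1), $y^{(K)}_{K+k}\in J$ for $-L\leq k<0$. Thus Lemma~\ref{lem:threshold}(ii) applies to $x$. Its conclusion consists of finitely many strict inequalities, so it also holds for $y^{(K)}_{K+k}$ far along the sequence. For large $L$, properties (J2) and (J1) now give the conclusion of (ii), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $Y$ is second countable, the unwanted sequences are covered by countably many neighborhoods $U_j$ from Lemma~\ref{lem:block}, with associated integers $L_j$. Choose $K_1<K_2<\cdots$ so large that the lemma applies and the blocks $I_j=[K_j-L_j,K_j+L_j]$ are disjoint, lie beyond $L_j$, and are at distance at least $3$ from $\cF$.

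We define $c_k$ recursively in $k$. Outside the blocks put $c_k=3/16$. If some $y'\in U_j$ satisfies the equations \eqref{eq:rec} with $k\leq L_j$, call $I_j$ \emph{active} and use on it the constants of Lemma~\ref{lem:block}. Otherwise put $c_k=3/16$ on $I_j$ as well. Let $\mathcal S$ be the set of solutions of \eqref{eq:rec}. By Lemma~\ref{lem:confine}, it is a compact subset of $\Sigma$.

No element of $\mathcal S$ is unwanted. Indeed, such an element would lie in some $U_j$. It would make $I_j$ active, and so contradict Lemma~\ref{lem:block}(i). Thus every $y\in\mathcal S$ has $y|_\cF\in\cK$ and $y_k\geq0.1$ for all $k\in\cD$. Lemma~\ref{lem:dependent} with $\cD'=\cD$ now shows that $y\mapsto y|_\cF$ is injective on $\mathcal S$.

This map is also onto $\cK$. Given $t\in\cK$, the Schauder--Tychonoff theorem gives a solution $y\in Y$ of \eqref{eq:trunc} with $y|_\cF=t$. We claim that $y_k>0.1$ for all $k\in\cD$, and that $y_k\in J$ if $k\in\cD$ is outside the active blocks or is the last index of one. This follows by induction on $k$. Outside the active blocks we use (J1). When an active block $I_j$ is reached, all earlier equations hold without truncation. So $\Phi_k(y)=\Phi_k(y')$ for $k\leq L_j$, where $y'$ is a sequence that made the block active. Lemma~\ref{lem:block}(ii) then carries the induction across $I_j$. Hence the truncation is never active, and $y\in\mathcal S$.

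Restriction to $\cF$ is therefore a homeomorphism $\mathcal S\to\cK$. For $t\in\cK$, let $\Omega_{t,\eps}$ be the domain of Proposition~\ref{prop:angles} that corresponds to the solution over $t$. These domains have the same invariants $A_m$ and $G_k$. They are isospectral by Proposition~\ref{prop:invariants}(i), which proves (ii).

By Proposition~\ref{prop:invariants}(iii), any domain with this spectrum is congruent to some $\Omega_b$ with $\|\beta\|\leq C(\lambda)\eps^2<\beta_0$. It has the same invariants. By Proposition~\ref{prop:angles}(ii), it is congruent to some $\Omega(\theta)$, and these angles solve \eqref{eq:rec}. Thus $t\mapsto[\Omega_{t,\eps}]$ is a continuous bijection from the compact space $\cK$ onto the isospectral set, which is Hausdorff. This proves (iii).

Since $|b_m|\leq r^m$, the maps $g$ continue across $\T$ and tend to the identity in $C^\infty$ as $\eps\to0$, uniformly in $t$. This gives real-analytic boundaries, strict convexity, and (iv). The perimeter is $2\pi$ by construction. For fixed $\eps$, noncongruence and the absence of symmetries follow from Proposition~\ref{prop:angles}(i). Finally, the spectral invariant $|\nu_1|$ equals $r^2\alpha_2=\eps^{43}$, so domains with different values of $\eps$ are not congruent either. This proves (i).
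\end{proof}

\end{document}
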